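\documentclass[11pt]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\D}{\nabla}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\title{Dimension-free curvature estimates for Ricci shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The compactness theorem of Haslhofer-M\"uller \cite{HM15} rests on an integral curvature estimate for Ricci shrinkers of dimension four with entropy bounded below. We prove an integral curvature estimate for all Ricci shrinkers, whose exponent and constant depend neither on the dimension nor on the entropy. We also show that the entropy of a nonflat shrinker is bounded away from zero uniformly in the dimension. Both results come from a dimension-free regularity theorem for the Ricci flow, which also yields universal volume gaps for Ricci-flat and for positive Einstein manifolds. The key ingredients are two inequalities relating the Nash entropy to its gradient and to the Fisher information of the heat kernel.
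\end{abstract}

\section{Introduction}

The aim of this paper is to prove curvature estimates for Ricci shrinkers that do not depend on the dimension and do not require noncollapsing. By a \emph{Ricci shrinker} we mean a complete connected Riemannian manifold $(M^n,g)$ with a smooth function $f$ solving
\begin{equation}
\Rc+\Hess f=\tfrac12 g.
\end{equation}
No curvature bound is assumed. As in \cite{HM11,HM15}, we let $p$ be a minimum point of $f$, normalize $f$ so that $(4\pi)^{-n/2}e^{-f}dV$ is a probability measure, and write $\mu=\mathcal W(g,f)$ for Perelman's entropy \cite{Per02}. Then $\mu\le0$ and
\begin{equation}
f-\mu=R+|\D f|^2 .
\end{equation}

Let us first describe how the entropy is known to control the curvature. Haslhofer-M\"uller \cite{HM15} obtained orbifold compactness of 4d shrinkers with $\mu\ge\underline\mu$ from the estimate
\begin{equation}\label{HM}
\int_{B_r(p)}|\Rm|^2\,dV\le C(r,\underline\mu),
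\end{equation}
which they derived from work of Cheeger-Naber \cite{CN15}. With the theorem of Jiang-Naber \cite{JN21}, their argument extends to every fixed dimension. At the top of the entropy range, Yokota \cite{Yok09} proved that a shrinker with $\mu\ge-\eps(n)$ is flat. These results rely on compactness arguments in a fixed dimension, which give no information on how the constants depend on $n$ or on $\underline\mu$.

Moreover, \eqref{HM} fails without the entropy bound. Positive Einstein metrics on $\#k(S^2\times S^2)$ with $k\to\infty$ were recently found by Ozuch \cite{Ozu26}, Li-Sun \cite{LS26}, Broder-Lafuente \cite{BL26} and Chu-Stern \cite{CS26}. They have bounded diameter, while $\int|\Rm|^2=64\pi^2(k+1)$.

We show that, after lowering the exponent, both the dimension and the entropy bound can be removed. A constant is called \emph{universal} if it is a pure number, so in particular independent of $n$. We always use the full tensor norm $|\Rm|^2=\sum R_{ijkl}^2$.

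\begin{thm}[Universal estimates for Ricci shrinkers]\label{thm_shr}
There are universal constants $\alpha,\eps>0$ and $C<\infty$ such that the following hold for every Ricci shrinker $(M^n,g,f)$ of every dimension.
\begin{enumerate}
\item[(i)] We have
\begin{equation}\label{main_est}
\int_M|\Rm|^\alpha\,(4\pi)^{-n/2}e^{-(f-\mu)}\,dV\le C.
\end{equation}
\item[(ii)] If $\mu\ge-\eps$, then $(M,g,f)$ is the Gaussian shrinker on flat $\RR^n$.
\end{enumerate}
\end{thm}

Since $f-\mu\le\frac14(d(\cdot,p)+\sqrt{2n})^2$ by \cite[Lem.~2.1]{HM11}, part (i) gives
\[
\int_{B_r(p)}|\Rm|^\alpha\,dV\le C(n,r)
\]
with no assumption at all. We know of no earlier estimate of this kind, even for $n=4$. If we do assume $\mu\ge\underline\mu$, then (i) shows that the set $\{|\Rm|>\lambda\}$ has normalized weighted volume at most $Ce^{-\underline\mu}\lambda^{-\alpha}$, whatever the dimension.

\begin{rem}
The gap in (ii) is optimal up to the value of $\eps$, since $\mu(S^n)\to\frac12\log(2/e)$ as $n\to\infty$. The exponent in (i) cannot be $2$, by the examples above. Our proof gives $\alpha=1/2000$, which is surely far from optimal. In particular, we do not recover \eqref{HM}.
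\end{rem}

Theorem \ref{thm_shr} follows from a result about Ricci flows. We consider complete Ricci flows $(M^n,g_t)$, defined on an open time interval, that either have bounded curvature on compact time intervals or are induced by a shrinker. For $s=t-\tau<t$, the heat kernel $K$ defines the measure
\[
d\nu_{x,t;s}=K(x,t;\cdot,s)\,dV_s=(4\pi\tau)^{-n/2}e^{-b}\,dV_s,
\]
and the \emph{pointed Nash entropy} is $\sN_{x,t}(\tau)=\int b\,d\nu_{x,t;s}-\frac n2\le0$.

\begin{thm}[Dimension-free regularity for the Ricci flow]\label{thm_flow}
There are universal constants $\alpha,\eps>0$ and $C<\infty$ such that the following hold for every flow as above, whenever the entropy in question is defined.
\begin{enumerate}
\item[(i)] If $\sN_{x,t}(\tau)\ge-\eps$, then $\tau^2|\Rm|^2(x,t)\le C\,|\sN_{x,t}(\tau)|$.
\item[(ii)] Without any smallness assumption,
\[
\frac1\tau\int_{t-\tau}^t\int_M(\tau|\Rm|)^\alpha\,d\nu_{x,t;s}\,ds\le Ce^{-\sN_{x,t}(3\tau)}.
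\]
\end{enumerate}
\end{thm}

\begin{cor}[Universal gaps]\label{cor_gap}
There is a universal constant $\eps>0$ with the following properties.
\begin{enumerate}
\item[(i)] An ancient flow as above with $\sN\ge-\eps$ at all points and scales is flat.
\item[(ii)] A complete Ricci-flat manifold with asymptotic volume ratio at least $1-\eps$ is Euclidean space.
\item[(iii)] A closed manifold $(Y^m,g)$, $m\ge2$, with $\Rc=(m-1)g$ and $\Vol(Y)\ge(1-\eps)\Vol(S^m)$ is the round sphere.
\end{enumerate}
\end{cor}

With constants depending on $n$, $\eps$-regularity for the Nash entropy is due to Hein-Naber \cite{HN14} and Bamler \cite{Bam20a}, and the volume gaps go back to Anderson \cite{And90}. For fixed $n$ and entropy bounded below, Bamler \cite{Bam20b} proved integral curvature bounds for all exponents less than $2$, and Li-Li-Wang \cite{LLW21} developed the compactness theory of shrinkers. What is new here is the uniformity in the dimension and in the degree of collapse. Our proof of Theorem \ref{thm_flow} uses no compactness argument, so all of its constants can be computed.

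The main ingredients are the two inequalities
\begin{equation}\label{ingredients}
|\D\sN|^2\le-\partial_\tau\sN
\qquad\text{and}\qquad
1-e^{\sN(\tau)}\le70\,\sD(4\tau).
\end{equation}
Here $\sD$ is the amount by which the Fisher information of the heat kernel falls short of its Euclidean value. The first inequality refines Bamler's bound $|\D\sN|^2\le\frac n{2\tau}-\inf R$ from \cite{Bam20a}. It lets us use the entropy itself as a cutoff function, in place of distance functions, whose Laplacian grows with $n$. The second is a dimension-free form of Colding's volume convergence theorem \cite{Col97}.

We borrow several ideas from earlier work. The Fisher information bound and its relation to $\sN$ are Bamler's. Almost splitting maps come from Cheeger-Colding \cite{CC96}, with parabolic versions in \cite{Bam20b,HJ23}. The use of martingales along the Ricci flow follows Haslhofer-Naber \cite{HN18}.

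\section{The proof}

Throughout, $C$ and $c$ denote positive universal constants. We first collect known facts and relate the Fisher information to splitting maps. We then prove the two inequalities \eqref{ingredients}, each followed by the part of Theorem \ref{thm_flow} that it gives.

\subsection{Preliminaries}

We write $A*B$ for a linear combination, with coefficients independent of $n$, of contractions of $A\otimes B$ in which every contracted pair consists of one index of $A$ and one index of $B$. No trace of a single factor occurs, so Cauchy-Schwarz gives $|A*B|\le C|A||B|$.

Let $\Box=\D_t-\Delta$, where $\D_t$ is Uhlenbeck's covariant time derivative. For functions $u$ and tensors $T$ we have
\begin{equation}\label{comm}
\Box\Rm=\Rm*\Rm,\qquad \Box\D u=\D\Box u,\qquad \Box\D T=\D\Box T+\Rm*\D T,
\end{equation}
see \cite[Sec.~2]{Ham93}. The last formula has this form because the terms containing $\Rc$ and $\D\Rc$ in $[\D_t,\D]$ and $[\Delta,\D]$ cancel. We use it only for tensors of rank at most four.

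Next we recall three groups of facts about the heat kernel. For closed flows they are due to Perelman, Hein-Naber and Bamler \cite{Per02,HN14,Bam20a}. See \cite{CMZ21} for complete flows with bounded curvature, and Li-Wang \cite{LW20,LW24} for shrinkers without curvature assumptions. We abbreviate $\nu=\nu_{x,t;s}$ and $\tau=t-s$.

First, the $\nu_{x,t;s}$ are probability measures. They satisfy the reproduction formula and the Poincar\'e inequality $\Var_\nu(\varphi)\le2\tau\int|\D\varphi|^2d\nu$. On each compact time interval, $R$ is bounded below and there is a smooth proper function $\rho\ge0$ with
\begin{equation}\label{rho}
|\D\rho|+|\Box\rho|\le1.
\end{equation}
On a shrinker, $\rho$ is a small multiple of $\sqrt{1+F}$, where $F=|t|(f_t-\mu)$ satisfies $\Box F=-n/2$ and $|\D F|^2\le F$.

Second, let $e_a$ be an orthonormal basis at $(x,t)$, and put $\xi_a=\D_{e_a}\log K(x,t;\cdot,s)$, with the derivative taken in $x$. These functions have mean zero for $\nu$. For bounded $\varphi$, the solution $u(x,t)=\int\varphi\,d\nu_{x,t;s}$ of the heat equation satisfies $\D_au=\int\varphi\,\xi_a\,d\nu$. The Fisher information matrix obeys
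\begin{equation}\label{fisher}
I_{ab}:=\int\xi_a\xi_b\,d\nu\le\frac{\delta_{ab}}{2\tau}
\end{equation}
in the sense of symmetric matrices. We define the \emph{Fisher deficit} by
\[
\sD(x,t,\tau):=n-2\tau\tr I\ge0 .
\]

Third, the function $w(x,t,\tau):=-\sN_{x,t}(\tau)$ is smooth, nonnegative and nondecreasing in $\tau$, and it tends to $0$ as $\tau\to0$. On a shrinker, $w\le-\mu$. With $\Box$ acting in $(x,t)$ at fixed $\tau$, we have
\begin{align}
(\Box+\partial_\tau)w&=\frac{\sD}{2\tau},\label{boxw}\\
\D_aw=-\int b\,\xi_a\,d\nu,\qquad \partial_\tau w&=\frac n{2\tau}-\int(|\D b|^2+R)\,d\nu.\label{dw}
\end{align}
Writing $S=\Rc+\Hess b-\frac g{2\tau}$, Perelman's monotonicity formula gives
\begin{equation}\label{mono}
\tau^2\partial_\tau w(x,t,\tau)\ge2\int_0^\tau\sigma^2\int|S|^2\,d\nu_{x,t;t-\sigma}\,d\sigma.
\end{equation}

Finally, let $(B_s)_{s\le t}$ be Brownian motion starting at $(x,t)$ and running backwards in time, with generator $\Delta_{g_s}$; see \cite{ACT08,HN18}. It does not explode, and $B_s$ has law $\nu_{x,t;s}$. For a smooth function $v$, the process $v(B_s,s)+\int_s^t\Box v(B_{t'},t')\,dt'$ is a local martingale. Hence, if $v\ge0$ and $\Box v\ge0$, then
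\begin{equation}\label{ito}
v(x,t)\ge\int v\,d\nu_{x,t;s}+\int_s^t\int\Box v\,d\nu_{x,t;t'}\,dt'.
\end{equation}
Formula \eqref{ito} holds with equality for every compactly supported $v$, and for every bounded $v$ such that $\Box v$ has a sign. If $T$ is a tensor with $\Box T=0$, then the stochastic parallel transport of $T(B_s,s)$ to $(x,t)$ is a local martingale with quadratic variation $2\int_s^t|\D T|^2dt'$.

\subsection{The Fisher deficit and splitting maps}

Norms of $\RR^n$-valued tensors include the sum over all components.

\begin{lemma}\label{lem_split}
Let $s=t-\tau$ and $\nu_{t'}=\nu_{x,t;t'}$, and identify $T_xM$ with $\RR^n$ by the basis $e_a$.
\begin{enumerate}
\item[(i)] For every $\delta>\sD(x,t,\tau)$ there is a bounded solution $u:M\times[s,t]\to\RR^n$ of $\Box u=0$ with
\[
|\D u(x,t)-\mathrm{id}|<\delta,\qquad\int_s^t(t'-s)\int|\D^2u|^2\,d\nu_{t'}\,dt'<\frac{\tau\delta}2 .
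\]
\item[(ii)] Conversely, if $u$ is a bounded solution and all singular values of $\D u(x,t)$ are at least $\frac12$, then
\[
\sD(x,t,\tau)\le8\int_s^t\int|\D^2u|^2\,d\nu_{t'}\,dt'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a bounded solution $u$, the function $v=|u|^2+2(t'-s)|\D u|^2$ is bounded by \eqref{fisher}, and $\Box v=-4(t'-s)|\D^2u|^2$. Thus
\begin{equation}\label{var}
\sum_a\Var_{\nu_s}(u_a)=2\tau|\D u|^2(x,t)+4\int_s^t(t'-s)\int|\D^2u|^2\,d\nu_{t'}\,dt'.
\end{equation}

For (i), choose initial data $u_a(\cdot,s)\in C_c^\infty(M)$ converging to $2\tau\xi_a$ in $L^2(\nu_s)$. Put $D=\mathrm{id}-2\tau I$, so that $0\le D\le\mathrm{id}$ and $|D|\le\tr D=\sD$. Then $\D u(x,t)\to\mathrm{id}-D$. By \eqref{var}, the double integral converges to
\[
\tau^2\big(\tr I-2\tau|I|^2\big)=\tfrac\tau2\langle\mathrm{id}-D,D\rangle\le\tfrac\tau2\sD .
\]

Part (ii) is the Cram\'er-Rao inequality. Compose $u$ with an affine map whose linear part has operator norm at most $2$, so that $u(x,t)=0$ and $\D u(x,t)=\mathrm{id}$. Then $\int u_a\xi_b\,d\nu_s=\delta_{ab}$, and \eqref{var} gives
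\[
0\le\sum_a\int(u_a-2\tau\xi_a)^2\,d\nu_s=4\int_s^t(t'-s)\int|\D^2u|^2\,d\nu_{t'}\,dt'-2\tau\sD .
\]
Since $t'-s\le\tau$, and undoing the affine map costs a factor of at most $4$, the claim follows.
\end{proof}

\subsection{A gradient estimate for the entropy}

\begin{prop}\label{prop_grad}
We have $|\D w|^2\le\partial_\tau w$.
\end{prop}

\begin{proof}
We prove this at $(x,0,\tau_0)$. Write $\tau=-t$ and $d\nu_t=d\nu_{x,0;t}=(4\pi\tau)^{-n/2}e^{-b}dV_t$, and let
\[
W=\tau(2\Delta b-|\D b|^2+R)+b-n .
\]
The conjugate heat equation and the contracted Bianchi identity give
\[
\Box(\tau b)=-W-\tfrac n2,\qquad\D W=2\tau\,e^b\operatorname{div}(e^{-b}S).
\]
Let $u$ be the bounded solution of the heat equation with $u(\cdot,-\tau_0)=\varphi\in C_c^\infty(M)$, and set $Z=\D(\tau b-\tau_0u)$. By \eqref{comm},
\[
\Box Z=-2\tau\,e^b\operatorname{div}(e^{-b}S).
\]
Note that $\int_{-\tau_0}^0\int|Z|^2d\nu_t\,dt<\infty$. Indeed, $\int|\D b|^2d\nu_t\le\frac n{2\tau}-\inf R$ by \eqref{dw}, and $2\iint|\D u|^2d\nu_t\,dt\le\sup\varphi^2$.

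By \eqref{rho} there are compactly supported cutoff functions $\chi_k\uparrow1$ with $|\D\chi_k|+|\Box\chi_k|\le C/k$. Integrating the divergence term by parts, we obtain
\begin{align*}
\frac d{dt}\int\chi_k^2|Z|^2d\nu_t\le{}&\int\chi_k^2\big(-2|\D Z|^2+4\tau\langle S,\D Z\rangle\big)d\nu_t\\
&+\frac Ck\int\big(\chi_k^2|\D Z|^2+\tau^2|S|^2+|Z|^2\big)d\nu_t\\
\le{}&\Big(2+\frac Ck\Big)\tau^2\int|S|^2d\nu_t+\frac Ck\int|Z|^2d\nu_t
\end{align*}
for large $k$. We integrate in time, let $k\to\infty$ and use \eqref{mono} to get
\[
\int|Z|^2d\nu_t\le\tau_0^2\int|\D(b-\varphi)|^2d\nu_{-\tau_0}+\tau_0^2\,\partial_\tau w(x,0,\tau_0).
\]
As $t\to0$ we have $\tau^2\int|\D b|^2d\nu_t\to0$, so the left side tends to $\tau_0^2|\D u|^2(x,0)$.

By the Poincar\'e inequality, $b\in W^{1,2}(\nu_{-\tau_0})$, and by completeness we can let $\varphi\to b$ in this space. Then $\D_au(x,0)=\int\varphi\,\xi_a\,d\nu_{-\tau_0}\to-\D_aw$ by \eqref{dw}, which proves the claim.
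\end{proof}

\subsection{The $\eps$-regularity theorem}

We first bound the curvature by the entropy when a suitable cutoff function is given.

\begin{lemma}\label{lem_local}
Let $\phi:M\times[t_0-r^2,t_0]\to[0,1]$ be smooth with compact support and $\phi(x_0,t_0)=1$. Suppose that $|\D\phi|\le r^{-1}$ and $\Box\phi\le r^{-2}$, and that $|\Rm|\le4r^{-2}$ on the support of $\phi$. Then
\[
r^4|\Rm|^2(x_0,t_0)\le C_1\,w(x_0,t_0,r^2)
\]
for a universal constant $C_1$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $t_0=0$. After multiplying $\phi$ by a function of $t$, we may also assume that it vanishes for $t\le-\frac12$, with $\Box\phi\le5$. For any tensor $T$ and $j\in\{2,4,6\}$,
\[
\Box(\phi^j|T|^2)\le-\phi^j|\D T|^2+C\phi^{j-2}|T|^2+2\phi^j|T||\Box T|.
\]
Fix a point $(y,t)$ in the support of $\phi$, and let $\iint$ denote integration over this support with respect to $d\nu_{y,t;t'}\,dt'$. Then
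\begin{equation}\label{energy}
\phi^j|T|^2(y,t)+\iint\phi^j|\D T|^2\le C\iint\big(\phi^{j-2}|T|^2+\phi^j|T||\Box T|\big).
\end{equation}
By \eqref{comm}, on the support we have $|\Box\Rm|\le C|\Rm|$ and $|\Box\D\Rm|\le C|\D\Rm|$. Applying \eqref{energy} to $\Rm$ with $j=2$, and then to $\D\Rm$ with $j=4$, gives Shi's estimate in the form
\begin{equation}\label{shi}
\phi^2|\D\Rm|\le C .
\end{equation}

We claim that
\begin{equation}\label{RmD}
\phi^4|\Rm|^2(y,t)\le C\,\sD(y,t,t+1).
\end{equation}
This is clear if $\sD\ge\frac12$. Otherwise, choose $\delta$ with $\sD<\delta<\frac12$, let $u$ be the map from Lemma \ref{lem_split}(i), and set $h=\D^2u$. Since $t'+1\ge\frac12$ on the support of $\phi$, we have $\iint|h|^2\le\delta$. By \eqref{comm},
\[
\Box h=\Rm*h,\qquad\Box\D h=\Rm*\D h+\D\Rm*h .
\]
Applying \eqref{energy} to $h$ with $j=2$ gives $\iint\phi^2|\D h|^2\le C\delta$. Applying it to $\D h$ with $j=4$ and using \eqref{shi} then gives $\phi^4|\D h|^2(y,t)\le C\delta$. On the other hand, the singular values of $\D u(y,t)$ are at least $\frac12$. So the Ricci identity shows that at $(y,t)$,
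\[
\tfrac14|\Rm|^2\le\sum_{a,i,k,l}\Big(\sum_qR_{iklq}\D_qu_a\Big)^2\le4|\D h|^2 .
\]
Letting $\delta\downarrow\sD$ proves \eqref{RmD}.

Finally, we apply \eqref{energy} at $(x_0,0)$ to $\Rm$ with $j=6$. Together with \eqref{RmD} this gives
\[
|\Rm|^2(x_0,0)\le C\int_{-1/2}^0\int\sD(y,t,t+1)\,d\nu_{x_0,0;t}(y)\,dt .
\]
By \eqref{boxw} and \eqref{ito}, applied to $v(y,t)=w(y,t,t+1)$, the double integral is at most $2w(x_0,0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flow}(i)]
Set $\eps=1/(4C_1)$. By scaling we may assume that $t=0$, $\tau=2$ and $w(x,0,2)\le\eps$. On $M\times(-1,0]$ consider
\[
\theta(y,t)=\int_{-2}^{-1}e^{-w(y,t,t-s)}\,ds\in(0,1].
\]
By \eqref{boxw} we have $\Box\theta\le0$. By Proposition \ref{prop_grad},
\[
|\D\theta|^2\le\int_{t+1}^{t+2}e^{-2w}\,\partial_\tau w\,d\tau\le\tfrac12 .
\]
Moreover, $\theta(x,0)\ge e^{-\eps}$. Define
\[
\psi=\theta-e^{-2\eps}+2t-\kappa\rho,
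\]
where $\kappa\in(0,1]$ is so small that $\psi(x,0)\ge\frac12(e^{-\eps}-e^{-2\eps})$. Then $\psi\le1$, $|\D\psi|\le2$ and $\Box\psi\le3$. The set $\{\psi\ge0\}$ is compact and lies in $\{t\ge-\frac12\}$. On this set $\theta\ge e^{-2\eps}$, so the monotonicity of $w$ gives
\begin{equation}\label{small}
w(y,t,\tfrac12)\le2\eps .
\end{equation}

Let $Q=\max\psi_+^2|\Rm|$. Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. For any point $(x_0,t_0)$ with $\psi_0:=\psi(x_0,t_0)>0$, the function $\phi=\chi(\psi/\psi_0)$ satisfies
\[
|\D\phi|^2\le C_2\psi_0^{-2},\qquad\Box\phi\le C_2\psi_0^{-2}
\]
for a universal constant $C_2\ge4$. On its support, $|\Rm|\le4Q\psi_0^{-2}$. Thus Lemma \ref{lem_local} applies at $(x_0,t_0)$ with
\[
r^2=\psi_0^2/\max\{Q,C_2\}\le\tfrac14 .
\]

If $Q\ge C_2$, take $(x_0,t_0)$ to be a point where $Q$ is attained. Then \eqref{small} gives
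\[
1=r^4|\Rm|^2(x_0,t_0)\le2C_1\eps=\tfrac12,
\]
which is impossible. Hence $Q<C_2$. We now take $(x_0,t_0)=(x,0)$. Then $r\ge c$, and we conclude that $|\Rm|^2(x,0)\le Cw(x,0,2)$.
\end{proof}

\subsection{The integral estimate}

We now show that a small Fisher deficit forces the entropy to be small. No a priori bound on the entropy is needed.

\begin{prop}\label{prop_vol}
We have $1-e^{-w(x,t,\tau)}\le70\,\sD(x,t,4\tau)$.
\end{prop}

\begin{proof}
We may assume that $t=0$, $\tau=1$ and $\sD(x,0,4)<\delta<\frac14$. Let $u$ be the map on $M\times[-4,0]$ from Lemma \ref{lem_split}(i), and put $a(t)=\int|\D^2u|^2d\nu_{x,0;t}$. Then $\int_{-2}^0a\,dt\le\delta$.

Let $B_t$ be Brownian motion from $(x,0)$. Since $\Box\D u=0$, the parallel transport $E_t$ of $\D u(B_t,t)$ is a local martingale. Let $T$ be the first time, going backwards from $0$, at which $|E_t-E_0|=\frac14$, and put $T=-2$ if this does not happen on $[-2,0]$. Optional stopping gives
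\begin{equation}\label{doob}
\mathbb P(T>-2)\le16\cdot2\int_{-2}^0a\,dt\le32\delta .
\end{equation}
For $t>T$ the singular values of $\D u(B_t,t)$ are at least $\frac12$, so Lemma \ref{lem_split}(ii) applies at $(B_t,t)$.

On $M\times(-2,0]$ consider
\[
v(y,t)=1-e^{-w(y,t,\sigma(t))/2},\qquad\sigma(t)=1+\tfrac t2 .
\]
The speed of $\sigma$ is chosen so that Proposition \ref{prop_grad} absorbs the gradient term. Indeed, by \eqref{boxw},
\[
\Box v=\tfrac12e^{-w/2}\Big(\frac{\sD}{2\sigma}-\tfrac12\partial_\tau w+\tfrac12|\D w|^2\Big)\le\frac{\sD(y,t,\sigma)}{4\sigma}.
\]
We have $0\le v\le1$. By Dini's theorem, $v\to0$ locally uniformly as $t\downarrow-2$. Therefore It\^o's formula, Lemma \ref{lem_split}(ii) and the reproduction formula give
\[
v(x,0)\le\mathbb P(T>-2)+\int_{-2}^0\frac4{t+2}\int_{t/2-1}^ta(t')\,dt'\,dt .
\]
A given $t'$ occurs in the inner integral only if $t'+2\le t+2\le2(t'+2)$. So the double integral is at most $(4\log2)\delta\le3\delta$, and \eqref{doob} gives $v(x,0)\le35\delta$. Since $1-e^{-w}\le2(1-e^{-w/2})$, letting $\delta\downarrow\sD$ proves the claim.
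\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_flow}(ii)]
By scaling we may assume that the basepoint is $(x,0)$ and the scale is $1$. Put $\nu_t=\nu_{x,0;t}$, $v=e^w-1$ and $V=v(x,0,3)$. By \eqref{boxw}, Propositions \ref{prop_grad} and \ref{prop_vol}, and the monotonicity of $w$,
\begin{equation}\label{key}
(\Box+2\partial_\tau)v=e^w\Big(\frac{\sD}{2\tau}+\partial_\tau w-|\D w|^2\Big)\ge\frac{v(y,t,\tau/4)}{140\,\tau}.
\end{equation}
For $t\in[-1,0]$ and $\tau\in(0,1]$ define
\[
m(t,\tau)=\int v(\cdot,t,\tau)\,d\nu_t,\qquad\mathcal M(\tau)=\int_{-1}^0m(t,\tau)\,dt .
\]
By \eqref{key}, the function $(y,t')\mapsto v(y,t',\tau+2(t'-t))$ is a nonnegative supersolution of the heat equation. Applying \eqref{ito} to it on $[t,0]$ gives $m(t,\tau)\le V$. For $\tau\le\frac12$ and $t\le-\tau/2$, applying \eqref{ito} on $[t,t+\tau/2]$ and integrating against $\nu_{t+\tau/2}$ gives
\[
m(t+\tfrac\tau2,2\tau)\ge m(t,\tfrac\tau4)+\frac1{280\,\tau}\int_0^{\tau/2}m(t+\ell,\tfrac\tau4)\,d\ell .
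\]
We integrate this over $t\in[-1,-\tau/2]$. Each resulting integral of $m(\cdot,\tau/4)$ omits a subset of $[-1,0]$ of length $\tau/2$, on which $m\le V$. Hence
\[
\mathcal M(2\tau)\ge\Big(1+\frac1{560}\Big)\Big(\mathcal M(\tfrac\tau4)-\tfrac\tau2V\Big).
\]
With $\gamma=560/561$, this shows that $\mathcal M(\tau/8)\le\gamma\mathcal M(\tau)+\frac\tau4V$ for all $\tau\le1$. Since $\mathcal M(1)\le V$, iteration gives
\begin{equation}\label{decay}
\mathcal M(8^{-k})\le2\gamma^kV\qquad(k\ge0).
\end{equation}

By part (i), there is a universal constant $C_3$ such that $|\Rm|(y,t)>C_38^k$ implies $v(y,t,8^{-k})>\eps$. By \eqref{decay}, the set of such points has measure at most $2\gamma^kV/\eps$ with respect to $d\nu_t\,dt$. For $\alpha=1/2000$ we have $8^\alpha\gamma<1$, and therefore
\[
\int_{-1}^0\int|\Rm|^\alpha\,d\nu_t\,dt\le C+C\sum_{k\ge0}8^{k\alpha}\gamma^kV\le C(1+V)=Ce^{w(x,0,3)}.\qedhere
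\]
\end{proof}

\subsection{Shrinkers and Einstein manifolds}

\begin{proof}[Proof of Theorem \ref{thm_shr}]
Let $(g_t,f_t)_{t<0}$ be the induced flow, with $g_{-1}=g$. The probability measures $d\pi_t=(4\pi|t|)^{-n/2}e^{-f_t}dV_t$ solve the conjugate heat equation. For $t<-1$ we have
\[
\pi_t=\int\nu_{x,-1;t}\,d\pi_{-1}(x),
\]
because the right side is the minimal nonnegative solution with final data $\pi_{-1}$, and both sides have mass one.

We apply Theorem \ref{thm_flow}(ii) at $(x,-1)$ with $\tau=1$, use $w\le-\mu$, and integrate in $x$ against $\pi_{-1}$. By self-similarity,
\[
\int_{-2}^{-1}|t|^{-\alpha}dt\cdot\int_M|\Rm|_g^\alpha\,d\pi_{-1}\le Ce^{-\mu},
\]
which is \eqref{main_est}.

If $\mu\ge-\eps$, then Theorem \ref{thm_flow}(i) applies at every point for all $\tau>0$. Letting $\tau\to\infty$ gives $\Rm=0$. Then $\Hess f=\frac12g$, so the shrinker is Gaussian.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_gap}]
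We decrease $\eps$ as needed. Part (i) follows by letting $\tau\to\infty$ in Theorem \ref{thm_flow}(i).

For (ii), suppose that the manifold is not flat. If its curvature is unbounded, point selection and the Bishop-Gromov inequality give a nonflat complete Ricci-flat limit with bounded curvature, whose asymptotic volume ratio is still at least $1-\eps$. So we may assume bounded curvature. Ni's theorem \cite{Ni04} then gives $\sN\ge\log(1-\eps)$, contradicting (i). Finally, a complete flat manifold with Euclidean volume growth is $\RR^n$.

For (iii), set $\omega=\Vol(Y)/\Vol(S^m)$. It suffices to show that $Y$ has constant curvature, since nontrivial quotients of $S^m$ have $\omega\le\frac12$. So suppose that $m\ge4$ and that the Weyl tensor $W_Y$ has $\Lambda:=\max|W_Y|>0$.

Let $X$ be the metric cone over $Y$, with radial coordinate $\varrho$. Away from the vertex it is Ricci-flat, and $|\Rm|=\varrho^{-2}|W_Y|$. By \eqref{comm} and Kato's inequality, $\Delta|\Rm|\ge-C|\Rm|^2$ where $\Rm\ne0$. At a maximum point of $|W_Y|$ on $\{\varrho=1\}$ this gives $(6-2m)\Lambda\ge-C\Lambda^2$. Hence
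\begin{equation}\label{Lambda}
\Lambda\ge cm .
\end{equation}

We want to apply Lemma \ref{lem_local} to the static flow on the regular part of $X$. Its proof does not use completeness. It uses only non-explosion, \eqref{fisher}, \eqref{boxw} and $w\ge0$, which we now check.

The vertex has zero capacity, so Brownian motion does not reach it. The space $X$ is $\mathrm{RCD}(0,m+1)$ by \cite{Ket15}. Its heat flow therefore satisfies the reverse Poincar\'e inequality \cite{AGS14}, which is \eqref{fisher}, as well as two-sided Gaussian bounds \cite{JLZ16}. These bounds and interior estimates justify differentiating under the integral sign, which gives \eqref{boxw}. The Li-Yau inequality \cite{Jia15} shows that $w$ is nondecreasing in $\tau$. By scaling and the Gaussian bounds, $w$ tends to its Euclidean value $0$ as $\tau\to0$, and to its value at the vertex as $\tau\to\infty$. The heat kernel based at the vertex is $\omega^{-1}(4\pi\tau)^{-(m+1)/2}e^{-\varrho^2/4\tau}$, so
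\[
0\le w\le-\log\omega .
\]

Now let $x_0$ be the point with $\varrho=\sqrt\Lambda$ over a maximum point of $|W_Y|$, so that $|\Rm|(x_0)=1$. Choose a radial cutoff function $\phi$ with $\phi(x_0)=1$, supported in $\{\frac12\sqrt\Lambda\le\varrho\le2\sqrt\Lambda\}$, such that
\[
|\D\phi|^2+|\Delta\phi|\le Cm/\Lambda .
\]
By \eqref{Lambda}, the right side is at most a universal constant. Since $|\Rm|\le4$ on the support of $\phi$, Lemma \ref{lem_local} applies with a universal $r\in(0,1]$. It gives $r^4\le-C_1\log\omega$, which is impossible if $\omega\ge1-\eps$ and $\eps$ is small enough. This proves Corollary \ref{cor_gap}.
\end{proof}

\end{document}
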